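\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\R}{Re}
\DeclareMathOperator{\I}{Im}

\begin{document}
\title[Ramanujan twists of the Laplacian]{Ramanujan twists of the Laplacian and the Riemann hypothesis for Selberg zeta-functions of cofinite Kleinian groups}
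\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every cofinite Kleinian group we construct irreducible unitary representations, of finite image and arbitrarily large dimension, whose Laplacians have spectrum in $[1+\eta,\infty)$ for a fixed $\eta>0$. It follows that every orientable finite-volume hyperbolic three-manifold has twisted Selberg zeta-functions that satisfy the Riemann hypothesis, and has finite covers that admit Ramanujan double covers.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a cofinite Kleinian group and $\chi$ a finite-dimensional unitary representation. Friedman \cite{Fr1,Fr2}, extending work of Elstrodt, Grunewald and Mennicke \cite{EGM}, studied the Selberg zeta-function $Z(s,\Gamma,\chi)$ and identified it, up to explicit factors, with the regularized determinant $\det(\Delta-(1-s^2))$. An eigenvalue $\lambda\ge1$ produces zeros on the critical line $\R(s)=0$. An \emph{exceptional} eigenvalue $\lambda<1$ produces a zero in $(0,1]$ and violates the Riemann hypothesis. The threshold $1$ is the bottom of the spectrum of hyperbolic three-space.

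For congruence groups, Selberg's eigenvalue conjecture asserts that $0$ is the only exceptional eigenvalue, and this has been verified for particular groups (see \cite{EGM}). A general lattice has no such arithmetic structure and may have many exceptional eigenvalues. One can still ask whether some twist $\chi$ removes them all.

For finite graphs the corresponding question was settled by Marcus, Spielman and Srivastava \cite{MSS}, who found one-sided Ramanujan double covers, and by Hall, Puder and Sawin \cite{HPS} in every degree. For hyperbolic surfaces, covers with asymptotically optimal spectral gap were obtained by Hide and Magee \cite{HM} and by Louder and Magee \cite{LM}. For the exact bound on surfaces, see the recent preprint \cite{RS}.

In dimension three the closest result is due to Magee and Thomas \cite[Theorem 1.4]{MT}. They prove that the fundamental group of a compact hyperbolic three-manifold has finite-dimensional unitary representations whose Laplacians have spectrum in $[1-o(1),\infty)$. By the work of Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP}, the images can be taken finite. These representations converge strongly to the regular representation of $\Gamma$. That forces the lowest eigenvalue to tend to $1$, but does not tell on which side of $1$ it lies. Magee and Thomas conjecture the analogous statement for covers, and expect it to hold without the $o(1)$.

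In this paper we remove the $o(1)$ for unitary representations, and in fact go strictly past $1$. We do this for every cofinite Kleinian group, with or without cusps or torsion. We also obtain covers with no new exceptional eigenvalues, once the given manifold is replaced by a finite cover.

\subsection*{Main Results}
We use the model $\HH=\{(z,r)\mid z\in\CC,\ r>0\}$ with metric $r^{-2}(|dz|^2+dr^2)$, distance $d$, volume form $dv$ and positive Laplacian $\Delta$. A discrete group $\Gamma<\PSL(2,\CC)$ is \emph{cofinite} if $\Gamma\backslash\HH$ has finite volume; this includes the cocompact case.

If $\chi$ is a unitary representation of a discrete group $\Gamma$ in a Hilbert space $V$, then $\Delta(\Gamma,\chi)$ denotes the self-adjoint Laplacian on the functions $f:\HH\to V$ that satisfy $f(\gamma P)=\chi(\gamma)f(P)$ and are square-integrable modulo $\Gamma$. Set
$$\lambda_0(\Gamma,\chi)=\inf\operatorname{spec}\Delta(\Gamma,\chi).$$

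\begin{thmA}
Let $\Gamma$ be a cofinite Kleinian group. There is an $\eta>0$ for which the following hold.
\begin{enumerate}
\item There are irreducible unitary representations $\chi$ of $\Gamma$, of finite image and arbitrarily large dimension, with $\lambda_0(\Gamma,\chi)\ge1+\eta$.
\item There are torsion-free subgroups $\Gamma'<\Gamma$ of arbitrarily large finite index, and characters $\psi:\Gamma'\to\{\pm1\}$, with $\lambda_0(\Gamma',\psi)\ge1+\eta$.
\end{enumerate}
\end{thmA}

The non-tempered irreducible unitary representations of $\PSL(2,\CC)$ are the spherical ones with eigenvalue in $[0,1)$. So the space $L^2(\Gamma\backslash\PSL(2,\CC),\chi)$ is tempered for the representations in (1).

Call a finite cover $M''\to M'$ of hyperbolic three-manifolds \emph{Ramanujan} if the Laplacian of $M''$ has no spectrum in $[0,1)$ on the orthogonal complement of the functions lifted from $M'$.

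\begin{corB}
Every finite-volume hyperbolic three-manifold has finite covers $M'$, of arbitrarily large degree, that admit connected Ramanujan double covers.
\end{corB}

\begin{corC}
Let $\Gamma$ be a torsion-free cofinite Kleinian group. For the representations in Theorem A(1), the function $Z(s,\Gamma,\chi)$ is entire and all of its zeros lie on the line $\R(s)=0$. The same holds for the functions $Z(s,\Gamma',\psi)$ from Theorem A(2).
\end{corC}

In the compact case the method is not limited to dimension three.

\begin{thmD}
Let $\Gamma$ be a cocompact lattice of orientation-preserving isometries of $\mathbb{H}^n$, $n\ge3$, and suppose that $\Gamma$ is virtually compact special. Then Theorem A holds for $\Gamma$ with $1+\eta$ replaced by $(n-1)^2/4+\eta$.
\end{thmD}

By \cite{BHW} this covers the standard cocompact arithmetic lattices in every dimension $n\geq 3$.

The number $\eta$ must depend on $\Gamma$: an embedded ball of radius $\rho$ in $\Gamma\backslash\HH$ gives $\lambda_0(\Gamma,\chi)\le1+\pi^2/\rho^2$ for all $\chi$. We do not control the exceptional eigenvalues of $M'$ itself, so Corollary B does not settle the conjecture of \cite{MT} on covers of a fixed manifold.

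The idea of the proof is to approximate a representation other than the regular one. Let $N$ be the normal subgroup generated by a sparse set of long relators, and let $\eps$ be the character of $N$ that equals $-1$ on each relator. With the trivial character, the loops in $N\backslash\HH$ lower the bottom of the spectrum (see \cite{Ja}). Our main new step, Theorem~\ref{thmInfinite}, shows that with the character $\eps$ they raise it. The theorems of Agol and Wise then let us approximate $\Ind_N^\Gamma\eps$ by signed permutation representations, and the heat kernel carries the strict inequality over to them.

\section{Signed Permutation Representations}\label{secSigned}
This section refines \cite[Theorem 1.1]{MT} by specifying the shape of the matrices. The reduction to virtually free groups follows \cite{GKMP}, and the use of a uniform Haagerup inequality follows \cite{LM}. Let $\reg_G$ denote the left regular representation of $G$.

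\begin{defn}
A countable group $G$ is \emph{signed} if it has a sequence of finite-dimensional representations $\rho_j$ by signed permutation matrices such that
\begin{equation}\label{eqDom}
\limsup_{j\to\infty}\|\rho_j(x)\|\le\|\reg_G(x)\|\qquad\text{for all }x\in\CC[G].
\end{equation}
\end{defn}

Condition \eqref{eqDom} says that the $\rho_j$ define a $*$-homomorphism from $C^*_r(G)$ to a product of matrix algebras modulo their direct sum. Hence, for every exact $C^*$-algebra $\mathcal A$,
\begin{equation}\label{eqDomCoeff}
\limsup_{j\to\infty}\|(1\otimes\rho_j)(x)\|\le\|(1\otimes\reg_G)(x)\|\qquad\text{for all }x\in\mathcal A\otimes\CC[G].
\end{equation}
Matrix algebras, the compact operators, and reduced $C^*$-algebras of free groups are exact \cite{BO}.

\begin{lem}\label{lemClosure}
Let $G$ be signed. Then so are its subgroups, the groups that contain it with finite index, and the products $F\times G$ with $F$ free of finite rank.
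\end{lem}
\begin{proof}
For subgroups, restrict. For overgroups of finite index, induce and use \eqref{eqDomCoeff} with matrix coefficients.

Send the generators of $F$ to independent uniform permutations of $n$ letters. Bordenave and Collins \cite{BC} prove that the resulting representation on $\CC^n\otimes\CC^n$, restricted to the orthogonal complement of the $S_n$-invariant vectors, converges strongly to $\reg_F$ in probability. That complement contains $\Lambda^2\CC^n$, where $S_n$ acts by signed permutations of the vectors $e_a\wedge e_b$, $a<b$. So $F$ is signed, say by representations $\rho'_i$.

Now consider $\rho'_i\otimes\rho_j$. Apply \eqref{eqDomCoeff} first as $i\to\infty$ with matrix coefficients, and then as $j\to\infty$ with $\mathcal A=C^*_r(F)$. A diagonal sequence satisfies \eqref{eqDom} for $F\times G$.
\end{proof}

\begin{thm}\label{thmRAAG}
Every subgroup of a finitely generated right-angled Artin group is signed.
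\end{thm}
\begin{proof}
We prove by induction on the number of generators that a right-angled Artin group $G$ is signed, and that for some length function and some polynomial $p$,
\begin{equation}\label{eqRD}
\|\reg_G(x)\|\le p(n)\|x\|_2\quad\text{if $x$ is supported on elements of length at most $n$.}
\end{equation}
Both statements hold for the trivial group. Assume them for $G$.

For a countable $G$-set $S$, let $F(S)$ be the free group on $S$, and give $F(S)\rtimes G$ the length $|wg|=|w|+|g|$. Write elements of its group algebra as $x=\sum x_gg$ with $x_g\in\CC[F(S)]$. If $x$ is supported in length at most $n$, Haagerup's inequality \cite{Ha}, which holds in any rank, gives
$$\|(xy)_k\|_2\le(n+1)^2\sum_g\|x_g\|_2\,\|y_{g^{-1}k}\|_2.$$
So $F(S)\rtimes G$ satisfies \eqref{eqRD} with the polynomial $p_1(n)=(n+1)^2p(n)$, which is independent of $S$.

Adjoin to $G$ a new generator that commutes with the subgroup $H$ spanned by some of the old generators. The result is $A=F(G/H)\rtimes G$, so $A$ satisfies \eqref{eqRD}. Since $H$ is a retract of the residually finite group $G$, it is the intersection of a decreasing sequence of finite-index subgroups $H_m$. Put $A_m=F(G/H_m)\rtimes G$. The product of $F(G/H_m)$ with the normal core of $H_m$ has finite index in $A_m$, so $A_m$ is signed by Lemma~\ref{lemClosure}.

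The natural maps $A\to A_m$ do not increase length, and they are eventually injective on each finite set. If $x\in\CC[A]$ is supported in length at most $n$, then for every $k$,
$$\limsup_{m\to\infty}\|\reg_{A_m}(x)\|^{2k}\le p_1(2kn)\,\|(x^*x)^k\|_{\ell^2(A)}\le p_1(2kn)\,\|\reg_A(x)\|^{2k}.$$
Taking roots and letting $k\to\infty$ gives $\limsup_m\|\reg_{A_m}(x)\|\le\|\reg_A(x)\|$. By a diagonal argument $A$ is signed.
\end{proof}

\section{The Twisted Laplacian on an Infinite Cover}\label{secInfinite}
\subsection{Notation}\label{ssNotation}
Put $L=\Delta-1$. For locally Lipschitz $\Phi$ and locally bounded $q$, the inequality $(L+q)\Phi\ge0$ is meant in the weak sense. We recall that the minimum of two such supersolutions is again one. We write $A^{+\rho}$ for the closed $\rho$-neighborhood of a set $A$.

Let $\gamma$ be parabolic or loxodromic, and let $\xi\in\partial\HH$ be a point that $\gamma$ does not fix. After conjugation the pair is in one of the following \emph{normal positions}. In each we define functions $\sigma,t$ on $\HH$ and a number $T$.
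\begin{itemize}
\item \emph{Parabolic.} Here $\gamma(z,r)=(z+1,r)$ and $\xi=0$. Put $\sigma=r$, $t=\R z$ and $T=1$.
\item \emph{Loxodromic.} Here $\gamma(z,r)=(e^{\ell+i\theta}z,e^\ell r)$ with $\ell>0$, $|\theta|\le\pi$, and $\xi=1$. Put $t=\frac12\log(|z|^2+r^2)$, $\sigma=re^{-t}$ and $T=\ell$.
\end{itemize}
In both cases $t\circ\gamma=t+T$ and $\sigma\circ\gamma=\sigma$. The function $\sigma$ depends only on $\gamma$. In the loxodromic case it is $1/\cosh$ of the distance to the axis. The Poisson kernel at $\xi$ is $\mathcal P_\xi=r/(|z-\xi|^2+r^2)$.

With $\sigma_0$ as in the next theorem, the \emph{tube} of $\gamma$ is the convex set
$$U=\{\sigma\ge\sigma_0\}.$$
It is a horoball or a neighborhood of the axis.

The next theorem makes a supersolution $\gamma$-invariant. The price is a potential $q'$ inside the tube, and this potential is harmless for functions that change sign under $\gamma$. The proof is in Appendix~\ref{appLocal}.

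\begin{thm}\label{thmLocal}
There are absolute constants $\ell_0\ge10$, $0<\sigma_0\le e^{-10}$, $\delta>0$ and $K>0$ with the following property. Let $(\gamma,\xi)$ be in normal position, with $\ell\ge\ell_0$ if $\gamma$ is loxodromic. Let $B\subset\{|t|<T/4\}$ be a closed half-space disjoint from $U$, and let $H$ be the opposite closed half-space. Let $\Phi$ be positive and locally Lipschitz, with $L\Phi\ge0$, in a neighborhood of $H$. Suppose that for some $c>0$,
\begin{equation}\label{eqClose}
|\log(\Phi/c\mathcal P_\xi)|\le\delta\quad\text{on }H.
\end{equation}
Then on $\bigcap_{j\in\ZZ}\gamma^jH$ there are $\gamma$-invariant functions $\Phi'>0$ and $q'\ge0$, with $\Phi'$ locally Lipschitz and $q'$ locally bounded and zero outside $U$, such that:
\begin{enumerate}
\item $\Phi'=\Phi$ on $H\cap\{|t|\le T/4\}$, and $(L+q')\Phi'\ge0$ in the interior of the domain.
\item At almost every point of $H\cap\{|t|<T/2\}$, either $\nabla\log\Phi'=\nabla\log\Phi$ or $|\nabla\log(\Phi'/\sigma)|\le K\sigma$.
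\item If $\varphi$ is locally Lipschitz on $U$ and $\varphi\circ\gamma=-\varphi$, then
\begin{equation}\label{eqTube}
\int_{\langle\gamma\rangle\backslash U}q'\,\Phi'^2|\varphi|^2\,dv\le\frac34\int_{\langle\gamma\rangle\backslash U}\Phi'^2|\nabla\varphi|^2\,dv.
\end{equation}
\end{enumerate}
\end{thm}

By the bounds on $\ell_0$ and $\sigma_0$, each nontrivial power of $\gamma$ moves each point of $\partial U$ a distance at least $10$.

Let $R\ge100$ be an absolute constant, large enough for the estimates of \S\ref{ssGlobal}. The implied constants there do not depend on $R$.

\begin{defn}
Let $\Gamma$ be torsion-free and cofinite. A nonempty conjugation-invariant set $\Rel\subset\Gamma$ is \emph{sparse} if
\begin{enumerate}
\item its elements are parabolic, or loxodromic with $\ell\ge\ell_0$;
\item distinct elements have tubes at distance at least $10R$;
\item every cusp of $\Gamma$ is fixed by a parabolic element of $\Rel$.
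\end{enumerate}
\end{defn}
We write $\U$ for the set of tubes of $\Rel$, and $\gamma_U$, $\sigma_U$ for the element and the function belonging to $U\in\U$. The goal of this section is:

\begin{thm}\label{thmInfinite}
Let $N$ be the group generated by a sparse set $\Rel$. Then $N$ is free, it has a character $\eps$ equal to $-1$ on $\Rel$, and $\lambda_0(N,\eps)>1$.
\end{thm}

\subsection{An Invariant Supersolution}\label{ssGlobal}
We need a standard fact about broken geodesics.

\begin{lem}\label{lemBroken}
Let $P_0,\dots,P_n$ be the vertices of a broken geodesic whose angles are at least $\pi/2$, and whose segments, except possibly the last, have length at least $10$. Put $a=d(P_0,P_1)$. Then $\angle P_1P_0P_n\le3e^{-a}$ and $d(P_0,P_n)\ge a-1$.
\end{lem}
\begin{proof}
By induction on $n$, the triangle $P_0P_1P_n$ has angle $\beta\ge\pi/2-3e^{-10}$ at $P_1$. Its angle $\alpha$ at $P_0$ satisfies $\tan(\alpha/2)\le e^{-a}\cot(\beta/2)$. Also $\sinh d(P_0,P_n)\ge\sinh a\,\sin(\min(\beta,\pi/2))$.
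\end{proof}

We now add the relators in batches, moving outward from a base point. The geometric part of this induction is a version of the windmill construction of Dahmani, Guirardel and Osin \cite{DGO}.

\begin{lem}\label{lemGlobal}
Let $\Rel$ be sparse and let $N$ be the group it generates. Then $N$ is free, the character $\eps$ exists, and the stabilizer in $N$ of each $U\in\U$ is $\langle\gamma_U\rangle$. Moreover, there are $N$-invariant functions $\Phi>0$ and $q\ge0$ on $\HH$ such that:
\begin{enumerate}
\item $\Phi$ is locally Lipschitz, $q$ is locally bounded and zero outside the tubes, and $(L+q)\Phi\ge0$;
\item the pair $(\Phi,q)$ satisfies \eqref{eqTube} on every tube;
\item $|\nabla\log\Phi|\le1+K\max(1,\sup_U\sigma_U)$ almost everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a point $o$ at distance $R$ from one tube. It is then at distance at least $R$ from all of them.

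We construct sets $\U_k\subset\U$, closed convex sets $W_k\ni o$, and functions $\Phi_k,q_k$. All of them will be invariant under the group $N_k=\langle\gamma_U\mid U\in\U_k\rangle$, and they will satisfy the following conditions.
\begin{enumerate}
\item[(a)] The tubes of $\U_k$ lie in $W_k$. All other tubes are at distance at least $R$ from $W_k$.
\item[(b)] For $U\in\U_k$, the stabilizer of $U$ in $N_k$ is $\langle\gamma_U\rangle$. There is a character $\eps_k$ of $N_k$ equal to $-1$ on all these $\gamma_U$.
\item[(c)] The pair $(\Phi_k,q_k)$ satisfies (1) and (2), with $\U_k$ in place of $\U$.
\item[(d)] For almost every $P$ there is an $A$ with $|\nabla\log(\Phi_k/\sigma_A)|\le K\sigma_A$ at $P$. Here $A$ is a tube of $\U_k$ or a point of $N_ko$, and for a point we put $\sigma_A=1/\cosh d(\cdot,A)$.
\end{enumerate}
Start with $\U_0=\emptyset$, $W_0=\{o\}$, $q_0=0$ and $\Phi_0=1/\cosh d(\cdot,o)$. This function satisfies $L\Phi_0=2\Phi_0^3>0$.

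Suppose that stage $k$ is complete, and write $W=W_k$. Let $\B$ be the set, possibly empty, of tubes that are not in $\U_k$ and are within distance $2R$ of $W$.

Two closed convex sets at positive distance are joined by a unique shortest segment. For $U\in\B$, let $[x_U,y_U]$ be this segment, with $x_U\in W$ and $y_U\in U$. Let $p_U$ be its midpoint, and $\Pi_U$ the plane perpendicular to it at $p_U$. Let $H_U\supset U$ and $B_U\supset W$ be the two closed half-spaces bounded by $\Pi_U$. Finally, let $\xi_U$ be the endpoint of the ray from $y_U$ through $x_U$.

\smallskip
\emph{Step 1: two narrow cones.} We claim that, seen from $p_U$, the sets
\begin{equation}\label{eqCones}
W^{+1}\cup\bigcup_{U'\in\B\setminus\{U\}}H_{U'}\qquad\text{and}\qquad U\cup\bigcup_{j\ne0}\gamma_U^jB_U
\end{equation}
lie at distance at least $R/2-2$, and within angle $O(e^{-R/2})$ of the directions of $x_U$ and $y_U$ respectively.

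For the convex sets $W^{+1}$ and $U$, apply Lemma~\ref{lemBroken} to a path that passes through the point of the set nearest to $p_U$. For $P\in H_{U'}$, apply it to $p_U,x_U,x_{U'},p_{U'},P$; here $d(x_U,x_{U'})\ge10R-4R$. For $P\in\gamma_U^jB_U$, apply it to $p_U,y_U,\gamma_U^jy_U,\gamma_U^jp_U,P$. In each case the angles are at least $\pi/2$ by convexity. This proves the claim.

In particular, the half-spaces $H_U$, $U\in\B$, are at mutual distance at least $1$. For fixed $U$, so are the half-spaces $\gamma_U^jB_U$, $j\in\ZZ$.

\smallskip
\emph{Step 2: the group.} Define convex sets
$$F=\bigcap_{U\in\B}B_U\supset W^{+1},\qquad F_U=\bigcap_{j\in\ZZ}\gamma_U^jH_U\supset U.$$
The group $N_k$ acts freely on $\B$, since an element that fixes $U$ also fixes $x_U$, and $\Gamma$ is torsion-free. Choose orbit representatives $U_i$.

The boundary of $N_k\backslash F$ consists of one copy of each plane $\Pi_{U_i}$. The boundary of $\langle\gamma_{U_i}\rangle\backslash F_{U_i}$ is one copy of $\Pi_{U_i}$. Gluing along these planes gives a hyperbolic manifold, and it is complete by the separation in Step 1. Its developing map is therefore an isometry onto $\HH$. This is the Klein combination, and it shows that
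\begin{equation}\label{eqFree}
N_{k+1}:=\langle N_k,\gamma_{U_1},\gamma_{U_2},\dots\rangle=N_k*\langle\gamma_{U_1}\rangle*\langle\gamma_{U_2}\rangle*\cdots.
\end{equation}
It also shows that the $N_{k+1}$-translates of $F$ and of the $F_{U_i}$ tile $\HH$ in a locally finite way, and that these tiles have stabilizers $N_k$ and $\langle\gamma_{U_i}\rangle$. Set $\U_{k+1}=N_{k+1}(\U_k\cup\B)$, and extend $\eps_k$ by $\gamma_{U_i}\mapsto-1$. Then (b) holds at stage $k+1$.

\smallskip
\emph{Step 3: the functions.} Fix $U=U_i$. We check the hypotheses of Theorem~\ref{thmLocal} for $\gamma_U$, $\xi_U$, $B_U$ and $\Phi_k$. In normal position, $B_U$ lies within euclidean distance $O(e^{-R/2})$ of $\xi_U$, so it lies in $\{|t|<T/4\}$. Since $H_U$ is disjoint from $W$, we have $L\Phi_k\ge0$ near $H_U$.

To verify \eqref{eqClose}, use coordinates in which $\xi_U=\infty$ and $x_U=(0,1)$. The Poisson kernel is then a multiple of $r$. The set $W$ lies in the half-space $B^*=\{|z|^2+r^2\ge1\}$, and $H_U$ is a euclidean half-ball about $0$ of radius at most $e^{-R/2}$.

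Let $P=(z,r)\in H_U$, and let $A\subset W$ be as in (d). We have $\sigma_A(P)\le2e^{-d(P,A)}=O(r)$. The vector $\nabla\log\sigma_A(P)$ differs by at most $\sigma_A(P)$ from the unit vector that points to the nearest point of $A$. Seen from $P$, all of $B^*$ lies within angle $O(r)$ of the upward direction. Therefore
$$|\nabla\log(\Phi_k/r)|=O(r)\quad\text{almost everywhere on }H_U.$$
In other words, the euclidean gradient of $\log(\Phi_k/r)$ is $O(1)$. The oscillation of this function on $H_U$ is thus $O(e^{-R/2})$, which is at most $\delta$.

Theorem~\ref{thmLocal} now gives $(\Phi',q')$ on $F_{U_i}$. Let $(\Phi_{k+1},q_{k+1})$ equal $(\Phi_k,q_k)$ on $F$ and $(\Phi',q')$ on each $F_{U_i}$, and extend by $N_{k+1}$-invariance. On both sides of $\Pi_{U_i}$, in a neighborhood of that plane, $\Phi_{k+1}$ coincides with $\Phi_k$. Hence (c) and (d) hold at stage $k+1$.

\smallskip
\emph{Step 4: the convex set.} Let $W_{k+1}$ be the closed convex hull of
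$$Z=N_{k+1}\Big(W^{+1}\cup\bigcup_{U\in\B}U\Big).$$
The parts of $Z$ on the two sides of $\Pi_U$ lie in the two sets \eqref{eqCones}. So a geodesic segment with endpoints in $Z$ can cross $\Pi_U$ only within distance $1$ of $p_U$. This is immediate in the Klein model centered at $p_U$.

The tiling cuts such a segment into pieces. A piece in $F_U$ has its endpoints in $U^{+(R+1)}$, so it lies in this convex set. A piece in $F$ has each endpoint within distance $1$ of $W$ or of some $p_U$. Quadrilaterals in $\HH$ are $2$-thin, so this piece lies within distance $3$ of $W\cup\bigcup_U[x_U,p_U]$.

Every point of the convex hull of $Z$ is within distance $1$ of a segment with endpoints in $Z$. Indeed, either it belongs to $Z$, or two points of $Z$ subtend an obtuse angle at it. Therefore
$$W_{k+1}\subset\Big(N_{k+1}\Big(W\cup\bigcup_{U\in\B}U^{+2R}\Big)\Big)^{+4}.$$
A tube outside $\U_{k+1}$ is at distance more than $2R$ from every $N_{k+1}$-translate of $W$, and at least $8R$ from every such translate of $U^{+2R}$, $U\in\B$. Its distance from $W_{k+1}$ is thus at least $2R-4\ge R$. This gives (a) and completes the induction.

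\smallskip
The set $W_k$ contains the ball of radius $k$ about $o$. By (a), every tube belongs to some $\U_k$, so $N=\bigcup N_k$. This group is free by \eqref{eqFree}. After stage $k$ the functions no longer change on $W_k$, and their limits $\Phi,q$ satisfy (1) and (2). Statement (3) follows from (d), since $|\nabla\log\sigma_A|\le1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmInfinite}}
Let $X=N\backslash\HH$. Let $u$ be a smooth $\eps$-automorphic function, compactly supported modulo $N$, with $\int_X|u|^2\,dv=1$. Put $\varphi=u/\Phi$. We use the ground state identity
$$|\nabla u|^2=\Phi^2|\nabla\varphi|^2+\langle\nabla\Phi,\nabla(|u|^2/\Phi)\rangle.$$
Testing $(L+q)\Phi\ge0$ against $|u|^2/\Phi$ gives the first inequality in
\begin{equation}\label{eqGround}
\int_X|\nabla u|^2\,dv-1\ \ge\ \int_X\big(\Phi^2|\nabla\varphi|^2-q\Phi^2|\varphi|^2\big)\,dv\ \ge\ \frac14\int_X\Phi^2|\nabla\varphi|^2\,dv.
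\end{equation}
The second follows from \eqref{eqTube}, because the sets $\langle\gamma_U\rangle\backslash U$, one for each $N$-orbit of tubes, embed disjointly in $X$. This already shows that $\lambda_0(N,\eps)\ge1$.

To obtain a strict inequality, let $\mathcal C$ be the union of the sets $\{\sigma_U>1\}$. These are horoballs, one at each cusp. The complement of $\mathcal C$ has a bounded fundamental set $\F_1$ for $\Gamma$. Fix $\gamma\in\Rel$ and a ball $\Omega$ containing $\F_1\cup\gamma\F_1$.

For $g\in\Gamma$ we have $g\gamma g^{-1}\in\Rel$, so $\varphi(g\gamma P)=-\varphi(gP)$. The Poincar\'e inequality on $g\Omega$ gives
$$4\int_{g\F_1}|\varphi|^2\,dv=\int_{\F_1}|\varphi(gP)-\varphi(g\gamma P)|^2\,dv(P)\le C\int_{g\Omega}|\nabla\varphi|^2\,dv,$$
with $C$ independent of $g$. By Lemma~\ref{lemGlobal}(3), the oscillation of $\log\Phi$ on $g\Omega$ is bounded independently of $g$. So we may insert the weight $\Phi^2$ on both sides, at the cost of a larger $C$. The balls $g\Omega$ have bounded overlap. Summing over $g\in N\backslash\Gamma$ and using \eqref{eqGround}, we find a $c_0>0$, independent of $u$, such that
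$$\int_X|\nabla u|^2\,dv\ge1+c_0(1-b),\qquad\text{where }b=\int_{N\backslash\mathcal C}|u|^2\,dv.$$

In each horoball of $\mathcal C$, placed in normal position, we have $u(z+1,r)=-u(z,r)$ and $r>1$. Wirtinger's inequality in the variable $\R z$ then gives $\int_X|\nabla u|^2\,dv\ge\pi^2b$. Either $b\le1/2$ or $b\ge1/2$, so
$$\lambda_0(N,\eps)\ge\min(1+c_0/2,\ \pi^2/2)>1.\qed$$

\section{Passage to Finite-Dimensional Representations}\label{secFinite}
\subsection{The Choice of the Relators}
A group is \emph{virtually compact special} if a subgroup of finite index is the fundamental group of a compact special cube complex. We use the following known theorems.
\begin{enumerate}
\item[(i)] (Haglund--Wise \cite{HW}.) The fundamental group of a compact special cube complex embeds in a finitely generated right-angled Artin group.
\item[(ii)] (Agol \cite{Ag}.) A word-hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex is virtually compact special, and so residually finite. This applies to the fundamental groups of closed hyperbolic three-manifolds.
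\item[(iii)] (Wise \cite{Wi}; see also \cite{AGM}.) Let $G$ be word-hyperbolic and virtually compact special, and let $\langle g\rangle$ be an infinite malnormal cyclic subgroup. There is a $k_0\ge1$ such that $G/\langle\!\langle g^k\rangle\!\rangle$ is word-hyperbolic and virtually compact special for all large multiples $k$ of $k_0$. This is a case of the malnormal special quotient theorem.
\item[(iv)] (Thurston \cite{Th}.) Filling all cusps of an orientable finite-volume hyperbolic three-manifold along sufficiently long slopes gives a closed hyperbolic three-manifold.
\end{enumerate}

\begin{lem}\label{lemRelators}
Let $\Gamma$ be a cofinite Kleinian group. There are torsion-free finite-index subgroups $\Gamma_2<\Gamma_1<\Gamma$ and a sparse set $\Rel\subset\Gamma_1$, with associated pair $(N,\eps)$, such that:
\begin{enumerate}
\item $N\subset\Gamma_2$, and $\eps$ extends to a character $\tilde\eps:\Gamma_2\to\{\pm1\}$;
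\item $\Gamma_2/N$ is signed and non-amenable.
\end{enumerate}
\end{lem}
\begin{proof}
By Selberg's lemma we may assume that $\Gamma$ is torsion-free. We first choose $\Gamma_1$ and $\Rel$ so that $\Gamma_1/N$ is word-hyperbolic, virtually compact special and non-amenable.

Suppose that $\Gamma$ has cusps. Take $\Gamma_1=\Gamma$ and fix disjoint horoball neighborhoods of the cusps. At each class of cusps choose a primitive parabolic element with a long translation, and let $\Rel$ consist of the conjugates of these elements. As the translations grow, the tubes recede into the fixed horoballs, so $\Rel$ is sparse. The quotient has the required properties by (iv) and (ii).

Suppose that $\Gamma$ is cocompact. Let $g$ generate the stabilizer of an axis, and let $U$ be its tube. This is also the tube of every $g^k$, $k\geq1$. Only finitely many double cosets $\langle g\rangle a\langle g\rangle$ satisfy $d(U,aU)<10R$. The group $\langle g\rangle$ is a centralizer in a residually finite group, so it is separable. Hence some finite-index subgroup $\Gamma_1\ni g$ avoids all these double cosets except $\langle g\rangle$ itself.

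For large $k$, the $\Gamma_1$-conjugacy class $\Rel$ of $g^k$ is then sparse. The subgroup $\langle g\rangle$ is malnormal, so we may choose $k$ as in (iii). The group $\Gamma_1/N$ is not virtually cyclic, because $N$ is free and $\Gamma_1$ has cohomological dimension greater than two. Being word-hyperbolic, it is therefore non-amenable.

In both cases $\eps$ is invariant under conjugation by $\Gamma_1$. So $\Gamma_1/\ker\eps$ is a central extension of $\Gamma_1/N$ by $\{\pm1\}$. Let $Q$ be the preimage, in this extension, of a compact special subgroup of finite index. Then $Q$ is word-hyperbolic, and it acts properly and cocompactly, with kernel $\{\pm1\}$, on a CAT(0) cube complex. By (ii) it has a finite-index subgroup $Q'$ that does not contain $-1$.

Let $\Gamma_2$ be the preimage of $Q'\times\{\pm1\}$, and let $\tilde\eps$ be the projection to the second factor. By (i), the group $\Gamma_2/N\cong Q'$ embeds in a finitely generated right-angled Artin group. So it is signed by Theorem~\ref{thmRAAG}.
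\end{proof}

\subsection{The Heat Kernel}
Put $G=\Gamma_2/N$ and choose $\rho_j$ as in \eqref{eqDom}. Define representations of $\Gamma_2$ by
$$\chi_j=\tilde\eps\otimes\rho_j,\qquad\chi_\infty=\tilde\eps\otimes\reg_G\cong\Ind_N^{\Gamma_2}\eps.$$
Inducing a representation does not change its Laplacian, up to unitary equivalence. Thus $\lambda_0(\Gamma_2,\chi_\infty)=\lambda_0(N,\eps)$. The next lemma applies the principle of \cite{HM} that norm bounds in the group algebra control the bottom of the spectrum.

\begin{lem}\label{lemHeat}
We have $\liminf_{j\to\infty}\lambda_0(\Gamma_2,\chi_j)\ge\lambda_0(N,\eps)$.
\end{lem}
\begin{proof}
Write $\Delta_j=\Delta(\Gamma_2,\chi_j)$. Let $\F$ be a fundamental domain for $\Gamma_2$ made of a bounded set and finitely many cusp sectors. For $Y>1$, let $\F_Y$ be the bounded part of $\F$ where $\sigma_U\le Y$ for all $U$. Let $\mathfrak p$ denote multiplication by its indicator function.

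At each cusp, $\Gamma_2$ contains a parabolic element of $\Rel$, and this element acts in $\chi_j$ as $-1$. So Wirtinger's inequality gives $\|(1-\mathfrak p)f\|\le(\pi Y)^{-1}\|\nabla f\|$. Since $\|\nabla e^{-\Delta_j}f\|\le\|f\|$, it follows that
\begin{equation}\label{eqCut}
\|e^{-\Delta_j}-\mathfrak p\,e^{-\Delta_j}\mathfrak p\|\le1/Y\qquad\text{for all }j.
\end{equation}

At time $1$ and distance $\rho$, the heat kernel of $\HH$ is
$$k(\rho)=(4\pi)^{-3/2}\frac{\rho}{\sinh\rho}\,e^{-1-\rho^2/4}.$$
Let $a_\gamma$ be the Hilbert--Schmidt operator on $L^2(\F_Y)$ with kernel $k(d(P,\gamma Q))$. The Poincar\'e series for the automorphic heat kernel (see \cite{Fr2}) reads
$$\mathfrak p\,e^{-\Delta_j}\mathfrak p=\sum_{\gamma\in\Gamma_2}a_\gamma\otimes\chi_j(\gamma),$$
and it holds for $j=\infty$ as well. The Gaussian decay of $k$ gives $\sum\|a_\gamma\|<\infty$. We may therefore apply \eqref{eqDomCoeff} to partial sums, with the compact coefficients $\tilde\eps(\gamma)a_\gamma$, and obtain
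$$\limsup_{j\to\infty}\|\mathfrak p\,e^{-\Delta_j}\mathfrak p\|\le\|\mathfrak p\,e^{-\Delta_\infty}\mathfrak p\|\le e^{-\lambda_0(N,\eps)}.$$
Combine this with \eqref{eqCut} and let $Y\to\infty$.
\end{proof}

\subsection{Proofs of Theorem A and Corollary B}
By Theorem~\ref{thmInfinite} we can write $\lambda_0(N,\eps)=1+2\eta$ with $\eta>0$. By Lemma~\ref{lemHeat}, $\lambda_0(\Gamma_2,\chi_j)\ge1+\eta$ for all large $j$.

Let $n_j$ be the least dimension of a nonzero subrepresentation of $\chi_j$, or equivalently of $\rho_j$. Then $n_j\to\infty$. Otherwise, subrepresentations of bounded dimension would subconverge to a finite-dimensional representation of $G$. By \eqref{eqDom} this limit would be weakly contained in $\reg_G$, which is impossible because $G$ is non-amenable.

Let $\chi$ be an irreducible constituent of $\Ind_{\Gamma_2}^\Gamma\chi_j$. It has finite image and satisfies $\lambda_0(\Gamma,\chi)\ge1+\eta$. By Frobenius reciprocity its dimension is at least $n_j$. This proves (1).

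The representation $\chi_j$ permutes the coordinate lines. Let $\Gamma'<\Gamma_2$ be the stabilizer of one line, and let $\psi:\Gamma'\to\{\pm1\}$ be its action on that line. Then $\Ind_{\Gamma'}^{\Gamma_2}\psi$ is a subrepresentation of $\chi_j$. So $[\Gamma_2:\Gamma']\ge n_j$ and $\lambda_0(\Gamma',\psi)\ge1+\eta$. This proves (2).

For Corollary B, pass first to the orientation cover and apply (2). The character $\psi$ is nontrivial, since $0$ is not in its spectrum. Put $M'=\Gamma'\backslash\HH$ and $M''=\ker\psi\backslash\HH$. The Laplacian of $M''$ is the direct sum of the Laplacian of $M'$ and $\Delta(\Gamma',\psi)$. \qed

\section{The Zeros of the Selberg Zeta-Function}
We now prove Corollary C. Let $\Gamma$ be torsion-free, and let $\chi$ be any finite-dimensional unitary representation with $\lambda_0(\Gamma,\chi)>1$.

If the stabilizer of a cusp fixed a nonzero vector, then the Eisenstein series would contribute the continuous spectrum $[1,\infty)$. So $\chi$ is regular at every cusp. The spectrum is therefore a discrete sequence $\lambda_m$, and there is no scattering matrix \cite{Fr1}.

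In the Selberg trace formula of \cite{Fr1} there are now no elliptic terms, and each cusp contributes a constant multiple of $g(0)$, where $g$ is the Fourier transform of the test function. Apply the formula to a difference of two resolvents, as in \cite[\S5]{Fr2}. For $\R(s)$ and $B$ large, this gives
\begin{multline*}
\frac1{2s}\frac{Z'}{Z}(s)-\frac1{2B}\frac{Z'}{Z}(B)=\sum_m\left(\frac1{\lambda_m-1+s^2}-\frac1{\lambda_m-1+B^2}\right)\\
+\frac{\vol(\Gamma\backslash\HH)\dim\chi}{4\pi}(s-B)-C_1\left(\frac1{2s}-\frac1{2B}\right),
\end{multline*}
where $C_1$ is a constant.

Thus $Z'/Z$ continues meromorphically to $\CC$. Its only poles are simple ones at $s=\pm i\sqrt{\lambda_m-1}$, and their residues are the multiplicities of the eigenvalues. Hence $Z(s,\Gamma,\chi)$ is entire and has exactly these zeros, which are also the zeros of $\det(\Delta-(1-s^2))$. Since $\lambda_m>1$ for all $m$, they lie on the line $\R(s)=0$. \qed

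\appendix
\section{Proof of Theorem~\ref{thmLocal}}\label{appLocal}
We restrict $\Phi$ to the slab $|t|<T/2$, extend it periodically, and repair it along the seams by taking a minimum with an explicit function. Gluing supersolutions by a minimum is classical; compare its use by Lohkamp \cite{Lo}.

Let $h>0$ be a small absolute constant, which is fixed at the end. All implied constants are independent of $h$. Put $\delta=h^2/2$. The constant $\ell_0$ is taken large, and $\sigma_0$ small, in terms of $h$.

\subsection{A Conformal Metric}
Let $g_0$ be $\sigma^2$ times the hyperbolic metric. In the parabolic case $g_0$ is euclidean. In the loxodromic case it is the product of $dt^2$ with a round hemisphere, on which $\sigma$ is the height function. Write $\nabla_0$, $D_0=\operatorname{div}_0\nabla_0$ and $dv_0$ for the operators and the volume form of $g_0$.

We have $L\sigma=\nu\sigma^3$, where $\nu=0$ in the parabolic case and $\nu=1$ in the loxodromic case. More generally, for smooth $w$,
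\begin{equation}\label{eqE}
L(\sigma e^w)=-\sigma^2E\cdot\sigma e^w,\qquad E=D_0w+|\nabla_0w|^2+\sigma^{-1}\langle\nabla_0\sigma,\nabla_0w\rangle-\nu.
\end{equation}

Write $\mathcal P_\xi=\sigma p$, and define $w_0$ and $\kappa$ as follows. In the parabolic case, with $a^2=(\I z)^2+r^2$,
$$p=\frac1{t^2+a^2},\qquad e^{w_0}=\kappa=\frac1{\frac14+a^2}.$$
In the loxodromic case,
$$p=\frac1{2\cosh t-2e^{-t}\R z},\qquad w_0=-\frac\ell2,\qquad\kappa=1;$$
note that $|e^{-t}\R z|\le1$. In both cases $0<\kappa\le4$.

Let $\tau$ be the signed distance from $t$ to the nearest point of $T/2+T\ZZ$. The \emph{seams} are the planes $\tau=0$, and the \emph{strips} are the sets $|\tau|\le h$. On the part of the strips that lies in $|t|\le T/2$ we have $|t|=T/2-|\tau|$, and so
\begin{equation}\label{eqKink}
\log p=w_0+\kappa|\tau|+O(h^2).
\end{equation}
At $\tau=0$ the error is at most $h^2/4$. Indeed, it is zero in the parabolic case and $O(e^{-\ell/2})$ in the loxodromic case.

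\subsection{The Functions $\Phi'$ and $q'$}
Let $m(\tau)=\sqrt{\tau^2+h^4}-h^2$. Then
$$m(0)=0,\quad|\tau|-h^2\le m\le|\tau|,\quad|m'|\le1,\quad0<m''\le h^{-2},\quad\int m''\,d\tau\le2.$$
On the strips define the smooth $\gamma$-invariant function $\Psi=c\,\sigma e^w$, where
$$w=w_0+(\kappa+\sqrt h)\,m(\tau)-h^2-h^2(1-e^{-\sigma}).$$
At $\tau=0$ we have $w\le w_0-h^2$. At $|\tau|=h$ we have $w\ge w_0+\kappa h+h^{3/2}-7h^2$. By \eqref{eqClose} and \eqref{eqKink}, for small $h$,
\begin{equation}\label{eqCross}
\Psi<\Phi\ \text{ where }|t|=T/2,\qquad\Psi>\Phi\ \text{ where }|t|=T/2-h.
\end{equation}

Let $\Phi^\flat$ be the $\gamma$-periodic extension of the restriction of $\Phi$ to $H\cap\{|t|<T/2\}$. On the strips put
$$\Phi'=\min(\Phi^\flat,\Psi),\qquad q'=\sigma^2\max(E,0),$$
with $E$ given by \eqref{eqE} and with $\Phi'=\Psi$ on the seams. Off the strips put $\Phi'=\Phi^\flat$ and $q'=0$.

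By \eqref{eqCross}, $\Phi'=\Psi$ near the seams, and $\Phi'=\Phi^\flat$ near the edges of the strips. In between, $\Phi'$ is the minimum of two supersolutions of $L+q'$. So $\Phi'$ is locally Lipschitz and (1) holds. Since $|\nabla w|=\sigma|\nabla_0w|=O(\sigma)$, statement (2) holds too.

Next we locate the support of $q'$. The functions $w_0$ and $\kappa$ have bounded first and second $g_0$-derivatives. In the parabolic case, $r^{-1}\partial_rw_0=-2\kappa$ and $r^{-1}\partial_r\kappa=-2\kappa^2$ are bounded as well. In both cases $\nabla_0\sigma\perp\nabla_0t$, $|\nabla_0\sigma|^2=1-\nu\sigma^2$, and $D_0\sigma$ is bounded. Hence
\begin{equation}\label{eqEbound}
E=(\kappa+\sqrt h)\,m''(\tau)-h^2e^{-\sigma}\,\frac{1-\nu\sigma^2}{\sigma}+O(1).
\end{equation}
The first term is at most $5h^{-2}$. If $\sigma_0$ is a small enough multiple of $h^4$, then $E<0$ wherever $\sigma<\sigma_0$. Thus $q'$ vanishes outside $U$.

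\subsection{The Inequality in the Tube}
Embed $\gamma$ in the flow
$$(z,r)\mapsto(z+x,r)\qquad\text{or}\qquad(z,r)\mapsto(e^{x(1+i\theta/\ell)}z,\,e^xr),\qquad x\in\mathbb R.$$
This flow increases $t$ at unit rate, and its time-$T$ map is $\gamma$. It preserves $g_0$, $\sigma$, $w_0$ and $\kappa$. Its $g_0$-speed is at most $1+h$ when $\ell_0$ is large.

Write $\Phi'=c\,\sigma f$. Then \eqref{eqTube} becomes
$$\int_{\langle\gamma\rangle\backslash U}\sigma^{-2}q'f^2|\varphi|^2\,\sigma\,dv_0\le\frac34\int_{\langle\gamma\rangle\backslash U}f^2|\nabla_0\varphi|^2\,\sigma\,dv_0.$$
The measure $\sigma\,dv_0$ is invariant under the flow. So it is enough to prove the inequality on each orbit in $U$, parametrized by $|t|\le T/2$. All integrals below are over this interval, and a dot denotes the derivative along the orbit.

The sign change is used here. Since $\varphi(t+T)=-\varphi(t)$, we have $2\sup|\varphi|\le\int|\dot\varphi|\,dt$. By the Cauchy--Schwarz inequality,
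\begin{equation}\label{eqSup}
\sup|\varphi|^2\le\frac14\int f^{-2}\,dt\int f^2|\dot\varphi|^2\,dt.
\end{equation}
On the strips $f\le e^w\le e^{w_0+O(h)}$. So \eqref{eqEbound} gives
\begin{equation}\label{eqLoss}
\int\sigma^{-2}q'f^2\,dt\le e^{2w_0}\big(2\kappa+O(\sqrt h)\big).
\end{equation}
By \eqref{eqClose} and \eqref{eqKink}, $f\ge e^{-O(h)}p$ on the whole interval. Thus
\begin{equation}\label{eqRes}
e^{2w_0}\int f^{-2}\,dt\le(1+O(h))\,J,\qquad\text{where }J=e^{2w_0}\int p^{-2}\,dt.
\end{equation}

We claim that $J$ and $\kappa J$ are both at most $1+h$. In the loxodromic case $\kappa=1$ and
$$J\le e^{-\ell}\int_{-\ell/2}^{\ell/2}(2\cosh t+2)^2\,dt=1+O(e^{-\ell/2}).$$
In the parabolic case $p\ge e^{w_0}$, so $J\le1$. Moreover, with $v=4a^2$,
$$\kappa J=\frac{\frac1{80}+\frac16a^2+a^4}{(\frac14+a^2)^3}=1-\frac{\frac15+v(v^2-v+\frac13)}{(1+v)^3}<1.$$
This proves the claim.

Multiplying \eqref{eqSup}, \eqref{eqLoss} and \eqref{eqRes} now gives
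$$\int\sigma^{-2}q'f^2|\varphi|^2\,dt\le\Big(\frac12+O(\sqrt h)\Big)\int f^2|\nabla_0\varphi|^2\,dt.$$
For small $h$ the factor is at most $3/4$. This proves (3). \qed

\section{Proof of Theorem D}
Put $\varrho=(n-1)/2$ and $L=\Delta-\varrho^2$. Only loxodromic relators occur. Their normal form is $(z,r)\mapsto e^\ell(Oz,r)$, where $z\in\mathbb R^{n-1}$ and $O\in\mathrm{SO}(n-1)$, and $\xi$ is a unit vector. Define $t,\sigma,g_0,p,w$ as before, with $\langle z,\xi\rangle$ in place of $\R z$.

We repeat \S\ref{secInfinite} and Appendix~\ref{appLocal} with one change. In the supersolution inequalities, in \eqref{eqTube}, and in the ground state substitution, $\Phi$ is replaced by $\Phi^\varrho$. The construction of $\Phi$ and all estimates for $\log\Phi$ stay the same. Three computations change.
\begin{enumerate}
\item The initial function satisfies $L\Phi_0^\varrho=\varrho(\varrho+1)\Phi_0^{\varrho+2}>0$.
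\item Equation \eqref{eqE} becomes $L(\sigma e^w)^\varrho=-\sigma^2E\cdot(\sigma e^w)^\varrho$, with
$$E=\varrho D_0w+\varrho^2|\nabla_0w|^2+\varrho\,\sigma^{-1}\langle\nabla_0\sigma,\nabla_0w\rangle-\varrho^2.$$
So the two main terms of \eqref{eqEbound} are multiplied by $\varrho$.
\item In the tube, the measure is still $\sigma\,dv_0$ and the weight is $f^{2\varrho}$. The bound in \eqref{eqLoss} becomes $e^{2\varrho w_0}(2\varrho+O(\sqrt h))$, while
$$e^{2\varrho w_0}\int f^{-2\varrho}\,dt\le\varrho^{-1}+O(h).$$
The two factors of $\varrho$ cancel, and the final constant is again $\frac12+O(\sqrt h)$.
\end{enumerate}
The flow through $\gamma$ still has speed at most $1+h$, because $O$ has a logarithm of norm at most $\pi$. The geometry in Lemma~\ref{lemGlobal} does not depend on the dimension.

In \S\ref{secFinite}, the hypothesis on $\Gamma$ allows us to apply (iii). The heat kernel of $\mathbb H^n$ also has Gaussian decay, which is all that Lemma~\ref{lemHeat} needs. The proof of Theorem A now applies without further change. \qed

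\end{document}
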